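\documentclass[10pt]{amsart}

\usepackage{amssymb, enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{recollection}[theorem]{Recollection}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\struct}{\mathcal{O}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Ch}{\mathrm{Ch}}
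\newcommand{\id}{\mathrm{id}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}

\begin{document}

\title{Lower bounds in the vector fields problem on smooth affine quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth affine quadric of odd dimension $n\neq 3$ over a field of characteristic $0$, and let $2^\nu$ be the largest power of $2$ dividing $n+1$. We show that it carries at least $2\nu-2\log_2\nu-1$ linearly independent vector fields, with no assumption on the quadratic form. By Adams' theorem this is asymptotically optimal. Over a number field we determine the maximal number of independent vector fields on every smooth affine quadric of dimension at least $4$ other than $7$ and $15$. Over a field of finite level we show that this number grows exponentially in $\nu$, and we give families for which it equals $2^\nu-1$. The proofs rest on trivializing Thom spectra over projective spaces away from subvarieties on which the form is isotropic.
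\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The span of a manifold is the maximal number of everywhere linearly independent vector fields on it. Write $N=n+1$ as $2^\nu$ times an odd number, let $\nu=c+4d$ with $0\le c\le 3$, and put $\rho(N)=2^c+8d$. The matrices of Hurwitz and Radon show that the span of the sphere $S^n$ is at least $\rho(N)-1$, a number lying between $2\nu-1$ and $2\nu+1$. Steenrod and Whitehead \cite{SW51} proved that the span is less than $2^\nu$, and Adams \cite{Ada62} proved that it equals $\rho(N)-1$.

The algebraic counterpart of $S^n$ is the affine quadric $Q^o=\{q=1\}$, where $q$ is a regular quadratic form of dimension $N$ over a field $k$. We denote by $\spn Q^o$ the maximal rank of a trivial direct summand of its tangent bundle. Ananyevskiy and Levine \cite{AL25} studied when the span is positive. Ananyevskiy and Fasel studied when it equals $n$, and proved the following.

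\begin{thmintro}[{\cite[Theorem~2]{AF26}}]
Let $k$ be perfect of characteristic different from $2$. If $n>0$ is even, then $\spn Q^o$ is either $0$ or $n$.
\end{thmintro}

They also settled the case $n\le 3$, gave necessary conditions and sufficient conditions for $\spn Q^o=n$ in odd dimensions, and asked for the value of the span in general. For odd $n$, the only lower bound we know of that applies to all $q$ and $k$ is the classical $\spn Q^o\ge 1$. The Hurwitz--Radon construction requires a large linear space of similarities of $q$ \cite{Sha00}, which a general form does not have. One may also forget $q$ and regard the tangent bundle as a stably free module, following Raynaud \cite{Ray68}. A theorem of Gant and Williams \cite{GW25} then gives $r$ vector fields if $k\supseteq\overline{\mathbb{Q}}$ and the James number $b_{r+1}$ divides $N$. This needs $24\mid N$ already for $r=2$, and never gives more than $\nu$ fields.

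From now on $k$ has characteristic $0$. Our first result says that every quadric has almost as many vector fields as the real sphere.

\begin{thmintro}\label{thm:A}
Let $n\ne 3$ be odd and let $\kappa$ be the least positive integer such that $\kappa+v_2(\kappa)\ge\nu$. Then for every $q$
\[
\spn Q^o\ \ge\ 2\kappa-1\ \ge\ 2\nu-2\log_2\nu-1 .
\]
If $q$ is positive definite with respect to some ordering of $k$, then also $\spn Q^o\le \rho(N)-1$, so that $\spn Q^o=2\nu+O(\log\nu)$.
\end{thmintro}
\noindent
The two bounds compare as follows.
\[
\begin{array}{c|cccccccccc}
\nu & 1&2&3&4&5&6&7&8&12&16\\ \hline
2\kappa-1 & 1&3&3&7&7&7&11&15&23&31\\
\rho(N)-1 & 1&3&7&8&9&11&15&16&24&32
\end{array}
\]
In particular, every smooth affine quadric of dimension $7,11,15,\dots$ has three independent vector fields. This fails in dimension $3$ by \cite[Corollary~7.5]{AF26}. For the fields of most interest in arithmetic and real geometry we close the gap.

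\begin{thmintro}\label{thm:B}
\begin{enumerate}[leftmargin=*]
\item Let $k$ be a number field and $n\ge 4$, $n\neq 7,15$. Then
\[
\spn Q^o=\begin{cases}\rho(N)-1 & \text{if $q$ is positive definite at some real place,}\\ n&\text{otherwise.}\end{cases}
\]
\item Suppose that the $u$-invariant $u$ of $k(\sqrt{-1})$ is finite and $N\ge 4u(\rho(N)-1)$. Then $\spn Q^o\ge\rho(N)-1$, with equality if $q$ is positive definite with respect to some ordering.
\end{enumerate}
\end{thmintro}
\noindent
Together with the results of \cite{AF26} for $n\le3$, the first part solves the vector fields problem over number fields outside two dimensions. The second part applies, for all but finitely many $n$, to the function field of any real variety.

When $-1$ is a sum of squares the answer is of a different order of magnitude. Recall that the level of $k$ is the least number of squares needed to write $-1$, and that it is a power of $2$.

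\begin{thmintro}\label{thm:C}
Let $k$ have finite level $s$, put $2^e=\max(8,4s)$, and let $n$ be odd. Then $\spn Q^o\ge 2^{\lfloor(\nu-1)/e\rfloor}$ for every $q$.
\end{thmintro}

For special forms we reach the bound of Steenrod and Whitehead.

\begin{thmintro}\label{thm:D}
Suppose that $\sqrt{-1}\in k$, that $N$ is not a power of $2$, and that $q$ contains a subform $\langle 1,-d\rangle\otimes q'$ with $\dim q'=2^\nu-1$. Then $\spn Q^o\ge 2^\nu-1$. Equality holds if moreover $k=k_0(t)$ and $q=t^{-1}q_0$ for an anisotropic form $q_0$ over $k_0$.
\end{thmintro}
\noindent
For instance, there is a quadric of dimension $47$ with span exactly $15$, while $S^{47}$ has span $8$.

As in the work of James \cite{Jam76}, Atiyah \cite{Ati61} and Crabb \cite{Cra80} in topology, we translate the existence of $r$ vector fields into a question about the Thom spectrum of a multiple of the Hopf bundle over $\PP^r$. The passage to the stable category uses the suspension theorem of Asok, Bachmann and Hopkins \cite{ABH23}, which was applied to Stiefel varieties in \cite{GW25} and is the reason for our assumption on the characteristic. Our main observation is that the Thom spectrum need not be trivial on all of $\PP^r$. One may discard a closed subset over which $q$ is sufficiently isotropic. For Theorem~\ref{thm:A} we discard a pair of disjoint conjugate linear subspaces, which doubles the range allowed by the James numbers. For Theorems~\ref{thm:B} and~\ref{thm:D} we discard a determinantal hypersurface. Theorem~\ref{thm:C} uses trivializations with finite coefficients instead.

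Theorem~\ref{thm:A} falls short of the statement one would most like to have, which we were unable to prove over an arbitrary field.

\begin{question}
Is $\spn Q^o\ge\rho(N)-1$ for every $k$, every $q$ and every $n\neq 3,7,15$?
\end{question}
\noindent
The answer is positive if $8\nmid N$ and in the cases covered by Theorem~\ref{thm:B}. For $n=3,7$ the inequality fails by \cite[Theorem~3]{AF26}.

\subsection*{Notations}
We use the following notation.
\\[5pt]
\begin{tabular}{l|l}
$k$ & a field of characteristic $0$\\
$q$, $Q^o$ & a regular quadratic form of dimension $N=n+1\ge 2$ and the quadric $\{q=1\}$\\
$v_2$, $\nu$ & the $2$-adic valuation and $v_2(N)$\\
$i(q)$ & the Witt index\\
$h$ & the hyperbolic plane $\langle 1,-1\rangle\in\GW(k)$\\
$L$ & the line bundle $\struct(1)$ on a projective space\\
$e_0$ & the first basis vector of $k^{r+1}$ and the corresponding point of $\PP^r$\\
$\Ch^*$ & the Chow ring modulo $2$
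\end{tabular}

\section{Preliminaries on stable cohomotopy of affine quadrics}

In this section we fix notation for Thom spectra and prove the vanishing results through which the quadratic form enters our arguments.

\begin{recollection}\label{rec:SH}
We write $\SH(V)$ for the motivic stable homotopy category of a $k$-scheme $V$ and $\one$ for its unit, and we use the six functor formalism \cite{CD19}. A virtual vector bundle $\zeta$ on $V$ has an invertible Thom spectrum $S^\zeta\in\SH(V)$, and $\zeta\mapsto S^\zeta$ is a homomorphism from $\K_0(V)$ to the Picard group of $\SH(V)$. For smooth $f\colon V\to\Spec k$ we put $V^\zeta:=f_\#S^\zeta$ and $V_+:=f_\#\one$. These are compact objects of $\SH(k)$. We need the following facts.
\begin{enumerate}[label=(\alph*)]
\item If $Z\subseteq V$ is a smooth closed subscheme with normal bundle $\mc{N}$, there is a cofiber sequence $(V\setminus Z)^\zeta\to V^\zeta\to Z^{\zeta+\mc{N}}$.
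\item Connectivity refers to the homotopy $t$-structure \cite{Mor05}. The sphere $S^{a,b}$ is $(a-b)$-connective, and $V^\zeta$ is $c$-connective if $\zeta$ has rank $c$. If $F$ is $c$-connective and $c>\dim V$, then $[V_+,F]=0$.
\item One has $[\one,\one]=\GW(k)$. For $m>0$ the $m$-th power map of $\mathbb{G}_m$ has degree $m_\epsilon$, where $2_\epsilon=h$ and $m_\epsilon=1+\frac{m-1}{2}h$ for odd $m$ \cite{Mor12}.
\end{enumerate}
\end{recollection}

\begin{definition}
A unimodular row of length $N$ on $Q^o$ is a morphism to $\A^N\setminus 0\simeq S^{2N-1,N}$, and so has a class in $[Q^o_+,S^{2N-1,N}]$. We denote by $x=(x_1,\dots,x_N)$ the row of coordinates and by $[x]$ its class. Note that $T_{Q^o}\cong\struct^N/\struct\cdot x$.
\end{definition}

\begin{lemma}\label{lem:vanishing}
Suppose that $i(q)\ge c\ge 1$. Then $[Q^o_+,F]=0$ for every $(N-c)$-connective $F\in \SH(k)$.
\end{lemma}
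\begin{proof}
Write $q=\sum_{j=1}^c u_jv_j+q'$, and let $Q'=\{q'=1\}$, which is empty or smooth of dimension $N-2c-1$. The closed subscheme $\{u=0\}\subseteq Q^o$ is $\A^c\times Q'$ and has trivial normal bundle of rank $c$. Its complement is an affine bundle over $(\A^c\setminus0)\times\A^{N-2c}$. Hence there is a cofiber sequence
\[
\one\oplus S^{2c-1,c}\to Q^o_+\to S^{2c,c}\wedge Q'_+ .
\]
The spectrum $S^{-2c,-c}\wedge F$ is $(N-2c)$-connective and $N-2c\ge0$. By Recollection~\ref{rec:SH}(b), neither outer term has a nonzero map to $F$.
\end{proof}

Part (2) of the next corollary is a version of \cite[Proposition~7.10]{AF26}. The identity used in (3) appears for $n=2$ in \cite[Appendix~B]{AF26}.

\begin{corollary}\label{cor:class}
\begin{enumerate}[leftmargin=*]
\item If $q$ is isotropic, then $[Q^o_+,S^{2N-1,N}]=0$.
\item For every $q$ the group $[Q^o_+,S^{2N-1,N}]$ is annihilated by $h$.
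\item If $q$ represents $-1$, then $[x]=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) is the case $c=1$ of Lemma~\ref{lem:vanishing}.

(2) We may assume that $q$ is anisotropic. It becomes isotropic over some quadratic extension $E=k(\sqrt d)$. On $\GW(E)$ the transfer is the Scharlau transfer along the trace \cite{Hoy14}. It sends $\langle\sqrt d\rangle$ to an isotropic binary form, that is, to $h$. The projection formula and (1) give $h\alpha=\operatorname{tr}_{E/k}(\langle\sqrt d\rangle\alpha_E)=0$ for every class $\alpha$.

(3) We may assume $q=-x_1^2+q'(x_2,\dots,x_N)$. Then $(x_1+1)^2=2x_1+q'$ on $Q^o$. Since $q'$ lies in the ideal $(x_2,\dots,x_N)$, the row $x$ is $\A^1$-homotopic to $(\frac12(x_1+1)^2,x_2,\dots,x_N)$. The class of this row is $\langle 2\rangle h$ times the class of $(x_1+1,x_2,\dots,x_N)$, and so vanishes by (2).
\end{proof}

\section{Vector fields and Thom spectra over projective spaces}

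In this section we reduce the construction of $r$ vector fields to an extension problem in $\SH(k)$, provided that $N\ge 2r+2$.

\begin{definition}
Put $\xi:=N(1-L)$ and $P_r:=(\PP^r)^\xi$. For an open $U\subseteq\PP^r$ containing $e_0$ we denote by $\iota\colon\one\to U^\xi$ the map induced by this point. We say that $[x]$ \emph{extends over} $\PP^r$ if it factors through $\iota\wedge\id\colon Q^o_+\to P_r\wedge Q^o_+$.

For $r<N$ let $H$ be the affine space of linear maps $k^{r+1}\to k^N$, let $W\subseteq H$ be the open subset of injective maps, and let $\pi\colon W\to\A^N\setminus 0$ be the evaluation at $e_0$. We point $W$ by the standard inclusion.
\end{definition}

The following lemma is an algebraic form of the classical approximation of Stiefel manifolds by stunted projective spaces.

\begin{lemma}\label{lem:Stiefel}
There is a map $\varepsilon\colon\Sigma^\infty W\to\iHom(P_r,S^{2N-1,N})$ with $2(N-r)$-connective cofiber such that $\iota^*\circ\varepsilon=\Sigma^\infty\pi$.
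\end{lemma}
\begin{proof}
Let $a\colon H\to\Spec k$ and $p\colon\PP^r\to\Spec k$ be the structure morphisms, with base changes $a'\colon\PP^r\times H\to\PP^r$ and $p'\colon\PP^r\times H\to H$. Consider the closed embeddings
\[
i\colon D:=H\setminus W\to H,\qquad \tilde\imath\colon\tilde D:=\{(\ell,f)\mid f(\ell)=0\}\to\PP^r\times H,
\]
and the proper projection $g\colon\tilde D\to D$. By localization, $a_\#i_*\one\simeq\Sigma^\infty H/W\simeq\Sigma\Sigma^\infty W$. The scheme $\tilde D$ is the kernel of the surjection of vector bundles $\PP^r\times H\to L^{\oplus N}$, so $a'_\#\tilde\imath_*\one\simeq S^{NL}$ by homotopy invariance. Since $p$ is smooth and proper, we obtain
\[
a_\#i_*g_*\one\simeq a_\#p'_*\tilde\imath_*\one\simeq p_*a'_\#\tilde\imath_*\one\simeq p_*S^{NL}\simeq\iHom(P_r,S^{2N,N}).
\]
Define $\Sigma\varepsilon$ by applying $a_\#i_*$ to the unit $\one\to g_*\one$. Restriction to $e_0\in\PP^r$ replaces $\tilde D$ by $\{f(e_0)=0\}$. Thus $\iota^*\circ\Sigma\varepsilon$ is the collapse map $H/W\to H/\{f(e_0)\neq0\}\simeq S^{2N,N}$, which is the suspension of $\pi$.

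For $1\le j\le r+1$ let $D_j\subseteq D$ be the locus of maps whose kernel has dimension $j$. It is smooth, its normal bundle $\mc{N}_j$ in $H$ has rank $c_j=j(N-r-1+j)$, and $g$ restricts to a $\PP^{j-1}$-bundle $g_j\colon\tilde D_j\to D_j$. By localization, proper base change and purity, the cofiber of $\Sigma\varepsilon$ is an iterated extension of the cofibers of the induced maps
\[
D_j^{\mc{N}_j}\to\tilde D_j^{\mc{N}_j-T_{g_j}}.
\]
For $j=1$ this map is an isomorphism, because $g_1$ is. For $j\ge2$ both sides are $(c_j-j+1)$-connective, and $c_j-j+1=j(N-r-2+j)+1\ge 2(N-r)+1$.
\end{proof}

\begin{recollection}\label{rec:ABH}
Let $\mc{X}$ be a weakly $S^{a,b}$-cellular pointed motivic space with $a-b\ge2$ and $b\ge2$. By \cite[Theorem~1]{ABH23}, the fiber of $\mc{X}\to\Omega^{2,1}\Sigma^{2,1}\mc{X}$ is weakly $S^{c,2b}$-cellular, where $c=\min(2a-1,a+2b-1)$. For $(a,b)=(2j+1,j+1)$ with $j\ge2$ this fiber is therefore $(2j-2)$-connected. Applying the theorem to the suspensions of $\mc{X}$, and using that $\Omega^{2,1}$ lowers connectivity by at most one, we get the same bound for the fiber of $\mc{X}\to\Omega^\infty\Sigma^\infty\mc{X}$. By obstruction theory, for smooth $V$ the map
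\[
[V,\mc{X}]\to[V_+,\Sigma^\infty\mc{X}]
\]
is surjective if $\dim V\le 2j-1$ and bijective if $\dim V\le 2j-2$.

This applies to $\mc{X}=\GL_N/\GL_j$. Indeed, $\GL_{j+1}/\GL_j\simeq S^{2j+1,j+1}$. For $l>j$ the map $\GL_l/\GL_j\to\GL_{l+1}/\GL_j$ is an $S^{2l,l+1}$-equivalence \cite[\S2.2]{AOSS25}, hence an $S^{2j+1,j+1}$-equivalence.
\end{recollection}

\begin{proposition}\label{prop:reduction}
\begin{enumerate}[leftmargin=*]
\item If $N\ge3$ and $[x]=0$, then $\spn Q^o=n$.
\item If $r\ge1$, $N\ge 2r+2$ and $[x]$ extends over $\PP^r$, then $\spn Q^o\ge r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mc{E}$ be the cokernel of the tautological map $\struct\to\struct^N$ on $\A^N\setminus0$, so that $x^*\mc{E}\cong T_{Q^o}$. Rank $l$ vector bundles on the smooth affine variety $Q^o$ are classified by $[Q^o,\mathrm{B}\GL_l]$ \cite[Theorem~1]{AHW17}. By Recollection~\ref{rec:ABH} with $j=N-1$, a class in $[Q^o,\A^N\setminus0]$ is determined by its stabilization. This proves (1).

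For (2), an extension of $[x]$ is a map $Q^o_+\to\iHom(P_r,S^{2N-1,N})$ whose composite with $\iota^*$ is $[x]$. Since $2(N-r)>n$, it lifts to $\Sigma^\infty W$ by Lemma~\ref{lem:Stiefel}. Put $j=N-r-1$, so that $j\ge 2$ and $2j-1\ge n$. The projection $\GL_N/\GL_j\to W$ is an $\A^1$-equivalence. By Recollection~\ref{rec:ABH}, the lift is the stabilization of some $f\in[Q^o,\GL_N/\GL_j]$. The classes $\pi f$ and $x$ agree stably, so they agree. The pullback of $\mc{E}$ to $\GL_N/\GL_j$ has the form $\struct^r\oplus\mc{E}'$. Hence the classifying map of $T_{Q^o}$ factors through $\mathrm{B}\GL_{n-r}$.
\end{proof}

\section{Vector fields on arbitrary quadrics}

In this section we prove Theorem~\ref{thm:A}. Put
\[
\Lambda:=\Z[L^{\pm1}],\qquad y:=L-1,\qquad w:=L+L^{-1}-2=L^{-1}y^2,
\]
so that $\K_0(\PP^r)=\Lambda/y^{r+1}\Lambda$. Let $\psi^m$ be the ring endomorphism $L\mapsto L^m$. Let $\mc{J}\subseteq y\Lambda$ be the subgroup generated by the elements $L^{mj}-L^j$ with $j,m\in\Z$ and $m$ odd. Finally, put
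\[
\mu(a):=\max\{j+v_2(j)\mid 1\le j\le a\},\qquad\mu(0):=0.
\]

\begin{recollection}\label{rec:AW}
Let $B:=w\Z_{(2)}[w]$, on which $\psi^3$ acts by $\psi^3w=w(w+3)^2$. The group
\[
J_b:=B/\bigl(w^bB+(\psi^3-1)B\bigr)
\]
is the $2$-primary part of the reduced $J$-group of $\C\PP^{2b}$, and $w$ is the class of the Hopf bundle \cite{Ada63,AW65}. By the theorems of Atiyah--Todd and Adams--Walker \cite{AT60,AW65}, the order of $w$ in $J_b$ is $2^{\mu(2b)}$.
\end{recollection}

\begin{lemma}\label{lem:relation}
If $b\ge1$ and $\nu>\mu(2b-1)$, then $2^\nu y\in\mc{J}+2y^{2b}\Lambda+y^{4b}\Lambda$.
\end{lemma}
\begin{proof}
For an odd prime $p$ the operator $\psi^p-1$ on $y\Lambda/y^{4b}\Lambda$ is triangular with diagonal entries $p^j-1$, $j\ge 1$. Its cokernel is thus finite of order prime to $p$. It follows that $y\Lambda/(\mc{J}+y^{4b}\Lambda)$ is a finite $2$-group, and we may localize at $2$. We write $\sim$ for congruence modulo $\mc{J}_{(2)}$.

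As $\nu-1\ge\mu(2b-2)$, the element $2^{\nu-1}w$ vanishes in $J_{b-1}$. Hence
\[
2^{\nu-1}w=(\psi^3-1)f+w^b(c+g)\qquad\text{with } f,g\in B,\ c\in\Z_{(2)}.
\]
We claim that $c$ is even. In $J_b$ we have $2^{\nu-1}w=cw^b$. The operator $\psi^3-1$ on $B$ is triangular with nonzero diagonal entries $9^j-1$, so the order of $w^b$ in $J_b$ is $2^{v_2(9^b-1)}=2^{3+v_2(b)}$. On the other hand,
\[
\mu(2b)=\max\bigl(\mu(2b-1),\,2b+1+v_2(b)\bigr)\quad\text{and}\quad\nu-1\ge\mu(2b-1)\ge2b-1 .
\]
Therefore the order of $2^{\nu-1}w$ in $J_b$ is at most $2^{2+v_2(b)}$, which proves the claim.

The Laurent polynomial $g$ is fixed by $\psi^{-1}$ and vanishes at $L=1$. So $g=g_0+\psi^{-1}g_0$ for some $g_0\in\Lambda_{(2)}$, and $w^bg\sim2w^bg_0$. Since $2y\sim w$, we conclude that
\[
2^\nu y\sim2^{\nu-1}w\sim w^b(c+2g_0)\in2y^{2b}\Lambda_{(2)}.\qedhere
\]
\end{proof}

The next lemma is Adams' argument with power maps of line bundles \cite{Ada63}. See \cite{AERY23} for a general motivic version.

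\begin{lemma}\label{lem:power}
Let $U\subseteq\PP^r$ be an open subset containing $e_0$, and suppose that the class of $\xi$ in $\K_0(U)$ lies in the image of $\mc{J}$. Then there is a map $\theta\colon U^\xi\to\one$ such that $\theta\iota=m_\epsilon$ for some odd $m>0$.
\end{lemma}
\begin{proof}
The elements $m_\epsilon$ with $m>0$ odd form a multiplicative subset of $\GW(k)$. Let $R$ be the corresponding localization of $\one$. For a line bundle $M$, the spectrum $S^M$ is the cofiber of $M^\times_+\to\one$, where $M^\times$ is the complement of the zero section. So for any $m\in\Z$ the morphism $z\mapsto z^{\otimes m}$ induces a map $S^M\to S^{M^{\otimes m}}$. This map is an isomorphism for $m=-1$, and for $m>0$ it is Zariski locally the multiplication by $m_\epsilon$. For odd $m$ it therefore becomes an isomorphism after smashing with $R$.

It follows that $R\wedge S^\xi\simeq R$ over $U$. By adjunction we obtain a map $U^\xi\to R$ whose restriction along $\iota$ is a unit, and we rescale so that this unit is $1$. Since $U^\xi$ and $\one$ are compact, clearing denominators gives $\theta$.
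\end{proof}

\begin{lemma}\label{lem:Adams}
If $q$ is positive definite with respect to some ordering of $k$, then $\spn Q^o\le\rho(N)-1$.
\end{lemma}
\begin{proof}
Over the real closure, $Q^o$ is the unit sphere. The existence of $r$ polynomial tangent vector fields of degree at most $d$ that are independent at every point of the unit sphere is a first order statement. By Tarski's principle it transfers to $\R$, where \cite{Ada62} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The upper bound is Lemma~\ref{lem:Adams}. We have $\kappa\le\nu$, hence $\kappa\ge\nu-v_2(\kappa)\ge\nu-\log_2\nu$. It remains to construct $2\kappa-1$ vector fields. For $\nu=1$ this is the classical fact that $\spn Q^o\ge1$.

Let $\nu\ge2$. Then $\kappa$ is even, since $j+v_2(j)\le (j-1)+v_2(j-1)$ for odd $j\ge3$. Put $\kappa=2b$ and $r=4b-1$. By the definition of $\kappa$ we have $\nu>\mu(2b-1)$. Moreover $N\ge8b=2r+2$. For $b=1$ this holds because $N\ne4$, and for $b\ge2$ because $N\ge2^{2b}$. By Corollary~\ref{cor:class}(1) and Proposition~\ref{prop:reduction}(1) we may assume that $q$ is anisotropic.

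Choose a quadratic extension $E/k$ over which $q$ is isotropic, and identify $k^{r+1}$ with $E^{2b}$. The two eigenspaces of the action of $E$ on $E^{2b}\otimes_kE$ define disjoint conjugate linear subspaces of codimension $2b$ in $\PP^r_E$. Hence either of them maps isomorphically onto a closed subscheme
\[
Z\subseteq\PP^r,\qquad Z\cong\PP^{2b-1}_E .
\]
Put $U:=\PP^r\setminus Z$. It contains $e_0$, as $Z$ has no rational points. The projection formula for $\PP^r_E\to\PP^r$ gives $[\struct_Z]=2(1-L^{-1})^{2b}$, so the ideal $2y^{2b}\Lambda$ maps to zero in $\K_0(U)$. Lemmas~\ref{lem:relation} and~\ref{lem:power} now provide $\theta\colon U^\xi\to\one$ with $\theta\iota=m_\epsilon$. The map
\[
\theta\wedge[x]\colon U^\xi\wedge Q^o_+\to S^{2N-1,N}
\]
restricts along $\iota$ to $m_\epsilon[x]$, which equals $[x]$ by Corollary~\ref{cor:class}(2).

Consider the cofiber sequence $F\xrightarrow{\partial}U^\xi\to P_r$, where $F=\Sigma^{-1}Z^{\xi+\mc{N}}$. The obstruction to extending $\theta\wedge[x]$ to $P_r\wedge Q^o_+$ is $\theta\partial\wedge[x]$, and it factors through $\id_F\wedge[x]$. Since $Z$ is a scheme over $E$, we have $F=f_\#F'$ for $f\colon\Spec E\to\Spec k$ and some $F'\in\SH(E)$. Thus
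\[
\id_F\wedge[x]=f_\#(\id_{F'}\wedge[x]_E)=0
\]
by Corollary~\ref{cor:class}(1). So $[x]$ extends over $\PP^r$, and Proposition~\ref{prop:reduction}(2) applies.
\end{proof}

\section{Vector fields from linear spaces of matrices}

In this section we show that a linear space of matrices gives rise to vector fields as soon as $q$ is sufficiently isotropic along its determinantal hypersurface. The matrices need not be similarities of $q$. We then deduce Theorem~\ref{thm:B}.

\begin{theorem}\label{thm:matrices}
Let $r\ge 1$ and $N\ge2r+2$. Let $A_0=1,A_1,\dots,A_r\in\mathrm{M}_N(k)$ and put $Z:=\{\det(\sum\lambda_jA_j)=0\}\subseteq\PP^r$. Suppose that
\[
i(q_{k(z)})\ge\operatorname{codim}_{\PP^r}(z)
\]
for every point $z$ of the scheme $Z$. Then $\spn Q^o\ge r$.
\end{theorem}
\begin{proof}
On $U:=\PP^r\setminus Z$ the map $\sum\lambda_jA_j\colon\struct^N\to L^{\oplus N}$ is an isomorphism. It gives $\theta\colon U^\xi\to\one$ with $\theta\iota=1$. For a closed subset $Y\subseteq Z$ put
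\[
G(Y):=\bigl[\bigl(P_r/(\PP^r\setminus Y)^\xi\bigr)\wedge Q^o_+,\ S^{2N,N}\bigr].
\]
The obstruction to extending $\theta\wedge[x]$ to $P_r\wedge Q^o_+$ lies in $G(Z)$. By Proposition~\ref{prop:reduction}(2) it suffices to show that $G(Y)=0$ for all $Y$, which we do by Noetherian induction.

Let $\alpha\in G(Y)$, and let $z$ be a generic point of $Y$, of codimension $c\ge1$ in $\PP^r$. Let $Y_0$ run over the smooth irreducible open neighborhoods of $z$ in $Y$ on which $L$ and the normal bundle are trivial. Recollection~\ref{rec:SH}(a) gives exact sequences
\[
G(Y\setminus Y_0)\to G(Y)\to[(Y_0\times Q^o)_+,S^{2(N-c),N-c}].
\]
By continuity, the colimit of the groups on the right is $[(Q^o_{k(z)})_+,S^{2(N-c),N-c}]$, computed in $\SH(k(z))$. It vanishes by Lemma~\ref{lem:vanishing}. Hence $\alpha$ comes from $G(Y\setminus Y_0)$ for some $Y_0$, and this group is zero by induction.
\end{proof}

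\begin{example}\label{ex:HR}
Let $N$ be even, let $r=\rho(N)-1$, and let $\sigma$ be the largest power of $2$ not exceeding $r$. The Hurwitz--Radon matrices have integer entries and satisfy $A_0=1$ and
\[
\Bigl(\sum\lambda_jA_j\Bigr)^T\Bigl(\sum\lambda_jA_j\Bigr)=\sum\lambda_j^2,
\]
see \cite{Sha00}. Thus $Z$ is supported on the quadric $\{\sum_{j=0}^r\lambda_j^2=0\}$. For $z\in Z$ the level of $k(z)$ is at most $r$, hence at most $\sigma$. Consequently the Pfister form $2\sigma\langle1\rangle$, the sum of $2\sigma$ squares, is hyperbolic over $k(z)$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The upper bounds are given by Lemma~\ref{lem:Adams}. For even $N$ we take $r$, $\sigma$ and $Z$ as in Example~\ref{ex:HR}.

(1) Suppose that $q$ is not positive definite at any real place. As $N\ge4$, it represents $-1$ by the Hasse--Minkowski theorem. Then $\spn Q^o=n$ by Corollary~\ref{cor:class}(3) and Proposition~\ref{prop:reduction}(1).

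It remains to prove that $\spn Q^o\ge\rho(N)-1$. This is trivial for $\nu=0$ and follows from Theorem~\ref{thm:A} for $\nu=1,2$. Let $\nu\ge3$, so that $2\sigma\ge8$ and $2\sigma$ divides $N$. If $q$ has signature $(p,p')$ at a real place, then
\[
\lfloor p/2\sigma\rfloor+\lfloor p'/2\sigma\rfloor\ge N/2\sigma-1 .
\]
By weak approximation there is thus a form $q'$ of dimension $N/2\sigma-1$ such that $2\sigma\langle1\rangle\otimes q'$ is a subform of $q$ at every real place. The same holds at the other places, because the codimension is at least $3$, and hence over $k$ \cite[63:21 and 66:3]{OM63}. Therefore
\[
i(q_{k(z)})\ge N/2-\sigma\qquad\text{for all } z\in Z.
\]
Theorem~\ref{thm:matrices} applies whenever $N/2-\sigma\ge r$. For $\nu=3,4,5$ we have $(r,\sigma)=(7,4),(8,8),(9,8)$, and the inequality holds unless $N=8,16,32$. For $\nu\ge6$ it follows from $N\ge2^\nu\ge4(2\nu+1)\ge4r$.

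Finally, let $N=32$. Then $N/2-\sigma=8=r-1$, so only the closed points of $Z$ remain to be checked. Their residue fields are totally imaginary number fields, over which $q$ has Witt index at least $14$. So Theorem~\ref{thm:matrices} applies again.

(2) We may assume that $N$ is even, so that $N\ge 4ur>u$. We may also assume that $q$ is anisotropic, and then $\sqrt{-1}\notin k$. Every anisotropic form $\phi$ over $k$ can be written as $(\langle1,1\rangle\otimes\phi')\perp\phi''$ with $\phi''$ anisotropic over $k(\sqrt{-1})$ \cite[Chapter~VII, \S3]{Lam05}. Here $\phi'$ is anisotropic and
\[
\dim\phi'+u\ge\tfrac12(\dim\phi+u).
\]
Iterating, we find a subform $4\sigma\langle1\rangle\otimes q'$ of $q$ with $\dim q'+u\ge(N+u)/4\sigma>u$. Thus $q'\neq0$. It follows that $N\ge4\sigma\ge2r+2$ and that $i(q_{k(z)})\ge2\sigma>r$ for all $z\in Z$. We conclude by Theorem~\ref{thm:matrices}.
\end{proof}

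\section{Fields of finite level: an exponential bound}

In this section we prove Theorem~\ref{thm:C}. Put $m:=\max(4,2s)$, so that $2m=2^e$. Let $Y$ be the cofiber of $m\colon\one\to\one$ and let $A:=\iHom(Y,Y)$. Since $4\mid m$, we have $m\cdot\id_Y=0$, as this holds for the topological Moore spectrum \cite[\S1]{AT65}. Hence also $m\cdot\id_A=0$. The argument below is modeled on the way powers of a self-map are made central in \cite{HS98}.

\begin{definition}
A \emph{$Y$-trivialization} of a virtual bundle $\zeta$ on $V$ is an isomorphism $\varphi\colon S^\zeta\wedge Y\to Y$ in $\SH(V)$. Its $j$-fold iterate $\varphi^j$ is a $Y$-trivialization of $j\zeta$. Conjugation by $\varphi$ is an automorphism $c_\varphi$ of the object $A$ of $\SH(V)$, which acts on endomorphisms of $Y$ by $c_\varphi(g)=\varphi\circ(\id\wedge g)\circ\varphi^{-1}$. One has
\[
c_{\varphi^j}=c_\varphi^j,\qquad (g\varphi)^j=g\,c_\varphi(g)\cdots c_\varphi^{j-1}(g)\,\varphi^j .
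\]
We call $\varphi$ \emph{good} if $(c_\varphi-1)^2=0$. This property is preserved by pullback.
\end{definition}

We use the following standard consequence of localization. Let $V=V'\cup V''$ be an open cover, and let $\alpha,\beta$ be composable morphisms in $\SH(V)$. Then
\begin{equation}\label{eq:product}
\alpha|_{V'}=0\ \text{ and }\ \beta|_{V''}=0\quad\Longrightarrow\quad\beta\alpha=0.
\end{equation}
Indeed, $\alpha$ factors through an object supported on $V\setminus V'$, and such an object is extended by zero from $V''$.

\begin{lemma}\label{lem:doubling}
Let $r\ge1$ and $\zeta=l(1-L)$. If $\zeta$ has a good $Y$-trivialization on $\PP^r$, then $2m\zeta$ has one on $\PP^{2r}$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the given trivialization. A nowhere vanishing section $a$ of $L^{\oplus (r+1)}$ on an open $V\subseteq\PP^{2r}$ defines a morphism $V\to\PP^r$ together with an identification of the pullback of $L$ with $L$. It thus gives a good $Y$-trivialization $\varphi_a$ of $\zeta$ on $V$. If two such sections $a,a'$ are everywhere linearly independent, the linear homotopy between them shows that $\varphi_a=\varphi_{a'}$.

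Write the coordinates on $\PP^{2r}$ as $a=(a_0,\dots,a_r)$ and $b=(b_1,\dots,b_r)$. Put
\[
U_1:=\{a\ne0\},\quad U_2:=\{b\ne0\},\quad b':=(b,0),\quad b'':=(0,b).
\]
The sections $b'$ and $b''$ are everywhere independent on $U_2$, so $\varphi_{b'}=\varphi_{b''}$. For the same reason, $U_1\cap U_2$ is covered by the open set where $a,b'$ are independent and the open set where $a,b''$ are independent. On each of these $\varphi_a=\varphi_{b'}$. Hence $\varphi_a=(1+\delta)\varphi_{b'}$ on $U_1\cap U_2$, where $\delta$ vanishes on both open sets. Put $c:=c_{\varphi_{b'}}$. By \eqref{eq:product} all products $c^i(\delta)c^j(\delta)$ vanish, so
\[
\varphi_a^{2m}=\Bigl(1+\sum_{j=0}^{2m-1}c^j(\delta)\Bigr)\varphi_{b'}^{2m}.
\]
Since $(c-1)^2=0$, we have $\sum_{j=0}^{2m-1}c^j=2m+m(2m-1)(c-1)=0$. Thus $\varphi_a^{2m}$ and $\varphi_{b'}^{2m}$ agree on $U_1\cap U_2$. By the Mayer--Vietoris sequence they are the restrictions of a $Y$-trivialization $\tilde\varphi$ of $2m\zeta$ on $\PP^{2r}$.

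On $U_2$ we have $c_{\tilde\varphi}=c^{2m}=1+2m(c-1)=1$, and likewise on $U_1$. So $\tilde\varphi$ is good by \eqref{eq:product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $j:=\lfloor(\nu-1)/e\rfloor$ and $r:=2^j$. We may assume $j\ge1$, so that $N\ge2r+2$. In $\K_0(\PP^1)$ we have $2(1-L)=L^{-1}-L$, and $S^{L^{-1}}\simeq S^L$ by the proof of Lemma~\ref{lem:power}. Hence $S^{2(1-L)}\simeq\one$ on $\PP^1$. Smashing with $Y$ gives a $Y$-trivialization whose conjugation action is the identity.

By Lemma~\ref{lem:doubling}, the bundle $2(2m)^j(1-L)$ has a $Y$-trivialization on $\PP^r$. So does $\xi$, because $2(2m)^j$ divides $N$. Composing with an automorphism of $Y$ defined over $k$, we may assume that it is the identity at $e_0$. By adjunction we get a retraction $\tau\colon P_r\wedge Y\to Y$ of $\iota\wedge\id_Y$.

The Pfister form $2s\langle1\rangle$ is hyperbolic, so $2s=sh$ in $\GW(k)$ and $m[x]=0$ by Corollary~\ref{cor:class}(2). Hence $[x]$ factors as
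\[
Q^o_+\xrightarrow{x'}Y\wedge S^{2N-2,N}\xrightarrow{\beta}S^{2N-1,N},
\]
where $\beta$ is the boundary map. Then $\beta\circ(\tau\wedge\id)\circ(\id_{P_r}\wedge x')$ extends $[x]$ over $\PP^r$, and Proposition~\ref{prop:reduction}(2) applies.
\end{proof}

\section{Quadrics of span $2^\nu-1$}

In this section we prove Theorem~\ref{thm:D}. For the upper bound we adapt the argument of Steenrod and Whitehead to the generic level set of an anisotropic form.

\begin{lemma}\label{lem:upper}
Let $q_0$ be an anisotropic form of dimension $N$ over $k_0$, and let $Q^o=\{q_0=t\}$ over $k_0(t)$. Then $\spn Q^o<2^\nu$.
\end{lemma}
\begin{proof}
Let $r=\spn Q^o$. The quadric is the generic fiber of $q_0\colon\A^N_{k_0}\to\A^1_{k_0}$. Clearing denominators, we obtain polynomial vectors $v_0=x,v_1,\dots,v_r$ on $\A^N_{k_0}$ that are independent outside finitely many fibers of $q_0$. Thus the cone $C:=\{q_0=0\}$ has an open neighborhood $V\subseteq\A^N_{k_0}$ such that they are independent on $V\setminus C$. The section $\sum\lambda_jv_j$ of $L^{\oplus N}$ on $\PP^r\times V$ vanishes only inside $\PP^r\times C$. Pulling back the Thom class along it gives a class in motivic cohomology with supports
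\[
\gamma\in\mathrm{H}^{2N,N}_{\PP^r\times C}(\PP^r\times V,\Z/2).
\]
The total reduced power operation $P$ of \cite{Voe03} multiplies the Thom class of a vector bundle by its total Chern class. Hence $P(\gamma)=(1+\lambda)^N\gamma$, where $\lambda=c_1(L)$.

Let $Q_0\subseteq\PP^N\setminus\A^N$ be the projective quadric of $q_0$, and put $\Omega:=\PP^N\setminus Q_0$. By Springer's theorem all subvarieties of $Q_0$ have even degree. Therefore
\[
\Ch^*(\PP^r\times\Omega)=\mathbb{F}_2[\lambda,z]/(\lambda^{r+1},z^{N+1}),
\]
where $z$ is the hyperplane class of $\PP^N$. The cone $C$ is closed in $\Omega$. By excision and forgetting supports, $\gamma$ gives a class $\bar\gamma\in\Ch^N(\PP^r\times\Omega)$ with $P(\bar\gamma)=(1+\lambda)^N\bar\gamma$.

Since $z$ vanishes on $V$, we have $z\bar\gamma=0$, so $\bar\gamma$ is either $0$ or $z^N$. Its restriction to $\{e_0\}\times\Omega$ is the class of the zero scheme of $x$, which is a rational point. Hence $\bar\gamma=z^N$. But $P(z^N)=z^N$, and we obtain $(1+\lambda)^N=1$ in $\mathbb{F}_2[\lambda]/(\lambda^{r+1})$. As $\binom{N}{2^\nu}$ is odd, this forces $r<2^\nu$.
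\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
In view of Lemma~\ref{lem:upper} it suffices to prove the lower bound, and we may assume $\nu\ge1$. Put $r=2^\nu-1$. Then $N\ge3\cdot2^\nu\ge2r+2$. Consider the algebra $K:=k[T]/(T^{2^\nu}-d)$, make $k^N$ a free $K$-module, and let $A_j$ be the multiplication by $T^j$ for $0\le j\le r$.

A point $z$ of the associated hypersurface $Z$ gives a nonzero noninvertible element of $K\otimes_kk(z)$. So $T^{2^\nu}-d$ is reducible over $k(z)$. By Capelli's criterion, $d$ is then a square or $-4$ times a fourth power in $k(z)$. As $\sqrt{-1}\in k$, it is a square in both cases. Hence $\langle1,-d\rangle\otimes q'$ is hyperbolic over $k(z)$, and $i(q_{k(z)})\ge r$. Theorem~\ref{thm:matrices} gives $\spn Q^o\ge r$.
\end{proof}

\begin{example}
Let $N=2l$ be even and not a power of $2$, and let $k=\C(d,b_1,\dots,b_l,t)$ be purely transcendental. The quadric
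\[
\sum_{j=1}^l b_j(x_{2j-1}^2-d\,x_{2j}^2)=t
\]
has span exactly $2^\nu-1$. If $16\mid N$, it has more vector fields than the real sphere of the same dimension, although its tangent bundle is not trivial.
\end{example}

\begin{remark}
The proofs of the lower bounds $2\kappa-1$, $\rho(N)-1$, $2^{\lfloor(\nu-1)/e\rfloor}$ and $2^\nu-1$ use nothing about $x$ except that it is a unimodular row. Under the same hypotheses they give trivial summands of these ranks in every vector bundle $\mc{V}$ on $Q^o$ with $\mc{V}\oplus\struct\cong\struct^N$.
\end{remark}

\end{document}
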